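\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Kee}{\mathbb K}
\newcommand{\Fee}{\mathbb F}
\newcommand{\Zee}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fst}{\mathfrak{st}}
\newcommand{\og}{\overline{\mathfrak g}}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\rs}{{\mathrm s}}
\newcommand{\rn}{{\mathrm n}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
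\DeclareMathOperator{\TR}{TR}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Main}{Main Theorem}

\begin{document}

\title[Toral rank bounds dimension]{The toral rank bounds the dimension of a simple modular Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of any characteristic $p>0$, the dimension of a simple finite-dimensional Lie algebra is bounded in terms of its absolute toral rank $r$: the logarithm of the dimension is $O(r^3p^r)$. For $p>3$, the existence of a bound follows from the classification. For $p=2$ and $3$, where there is no classification, it was known for $r=1$ and in part for $r=2$. The same bound holds for simple Lie superalgebras in every odd characteristic.

The proof is the same for all $p$ and uses no classification results. Its main step shows that every Cartan subalgebra, triangulable or not, lies in a proper subalgebra whose codimension is bounded in terms of the number of roots.

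As a consequence, the simple Lie algebras of a given toral rank fall into finitely many algebraic families. This is a weak, rank by rank, form of a conjecture of Dzhumadildaev and Kostrikin.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, the ground field $\Kee$ is algebraically closed of characteristic $p>0$; the cases of main interest are $p=2$ and $3$. Algebras and modules are finite-dimensional, and simple algebras are nonabelian. The letter $C$ stands for various positive constants that depend on $p$ only.

\subsection{Preparatory information}
We identify a simple Lie algebra $\fg$ with $\ad\fg\subset\End(\fg)$. Its \textit{restricted closure} is
\[
\og:=\Span(x^{p^j}\mid x\in\fg,\ j\geq0).
\]
This Lie algebra is closed under $p$th powers, and $[\og,\og]\subset\fg$. The \textit{absolute toral rank} $\TR(\fg)$ is the largest dimension of a torus in $\og$. For these notions, and for the theorems of Engel, Jacobson and Poincar\'e--Birkhoff--Witt (PBW) used below, see \cite{SF}.

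\subsubsection{Eigenvalues}
Let $z=z_\rs+z_\rn$ be the Jordan decomposition of an operator $z\in\End(\fg)$. Let $\rho(z)$ be the dimension over $\Fee_p$ of the additive group generated by the eigenvalues of $z$. If $\lambda_1,\dots,\lambda_{\rho(z)}$ is a basis of this group, then
\begin{equation}\label{ss}
z_\rs^{p^j}=\sum_i\lambda_i^{p^j}t_i\quad\text{for all }j\geq0,
\end{equation}
where the $t_i$ are linearly independent commuting diagonalizable operators with eigenvalues in $\Fee_p$. The Moore matrix $(\lambda_i^{p^j})$ has rank $\rho(z)$, so the powers $z^{p^j}$ with $j\geq\dim\fg$ span the torus $\Span(t_i)$. Hence $z_\rs$ and $z_\rn$ lie in every restricted subalgebra that contains $z$, and the function $\rho$ is lower semicontinuous. Set
\[
\rho(\fg):=\max_{x\in\fg}\rho(x).
\]
Then $1\leq\rho(\fg)\leq\TR(\fg)$, the first inequality by Engel's theorem.

\subsubsection{Roots}
Let $\fh$ be a Cartan subalgebra of $\fg$, for example the Fitting null component of a regular element. Every $\fh$-module $V$ is the direct sum of its generalized weight spaces $V_\gamma$. The weights $\gamma$ are functions on $\fh$, and \textbf{they need not be linear}. Let $\Delta$ be the set of nonzero weights of $\fg$, and let $\Gamma$ be its $\Fee_p$-span. The number $\dim_{\Fee_p}\Gamma$ is the \textit{toral rank of $\fh$}.

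For $\gamma\in\Gamma$ and large $j$, the function $\gamma^{p^j}$ is a polynomial; for a root, this is seen from the characteristic polynomial on $\fg_\gamma$. Therefore evaluation at a generic point of $\fh$ is injective on $\Gamma$, and
\begin{equation}\label{rk}
\dim_{\Fee_p}\Gamma\leq\rho(\fg).
\end{equation}

\subsubsection{Stabilizers}
The \textit{stabilizer} of a linear form $\chi$ on a Lie algebra $\fs$ is the subalgebra $\fst(\chi):=\{x\in\fs\mid\chi([x,\fs])=0\}$. Its codimension is the rank of the bilinear form $\chi([\,\cdot\,,\,\cdot\,])$. We estimate ranks as follows: if a bilinear form on $U\times W$ vanishes on $U_1\times W_1$, then
\begin{equation}\label{iso}
\text{its rank is at most }\codim U_1+\codim W_1.
\end{equation}

\subsection{Overview of the situation}
For $p>3$, the simple Lie algebras are classified; see \cite{PS08}. For $p=2$ and $3$, there is the conjecture of Dzhumadildaev and Kostrikin \cite{KD} that each of them is a deform of a member of some ``standard'' list. Bouarroudj, Lebedev, Leites and Shchepochkina \cite{BLLS} tested this conjecture on the algebras of Jurman and Kaplansky. Candidates for the list are discussed in \cite{BGLLS}, and computer searches continue to produce new examples \cite{CSS}. The study of examples leaves open a question that any classification has to answer:
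\begin{equation}\label{Q}
\begin{minipage}{11cm}
\textbf{Can simple Lie algebras of one and the same absolute toral rank have arbitrarily large dimension?}
\end{minipage}
\end{equation}

\subsubsection{For $p=2$ and $3$, only the smallest ranks have been treated}
Skryabin \cite{Sk} studied simple Lie algebras with a Cartan subalgebra of toral rank $1$. He deduced that $\TR(\fg)=1$ is impossible for $p=2$, and holds only for $\mathfrak{sl}(2)$ and $\mathfrak{psl}(3)$ for $p=3$. Premet and Strade \cite{PS06} posed the case $\TR(\fg)=2$ as a problem in both characteristics. For $p=2$, Grishkov and Zusmanovich \cite{GZ} solved it when $\fg$ has a Cartan subalgebra of toral rank $1$; a complete solution was announced by Grishkov and Premet, see \cite{GZ,BPQ}. There are partial results on restricted algebras of rank $3$ for $p=2$, see \cite{PM,BPQ}. We know of no published upper bound on the dimension for any rank $\geq3$ in these characteristics.

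\subsubsection{One Cartan subalgebra does not control the dimension}
The Zassenhaus algebras $\mathfrak{vect}'(1;(N))$, where the prime denotes the derived algebra, have Cartan subalgebras of toral rank $1$ and are arbitrarily large. So question \eqref{Q} has two parts. In the language of vectorial Lie algebras, one must bound first the number of indeterminates and then the shearing vector.

\subsubsection{What is borrowed}
The plan of \S\ref{secCartan} is to bound a number by a function of its own logarithm. This idea comes from the Block--Wilson inequality \cite{BW,PS99}, which was proved for large $p$, for triangulable Cartan subalgebras, and with the help of the classification in rank $1$. Lemmas \ref{rankone} and \ref{forms} remove these three restrictions. Lemma \ref{solv} rests on the standard theory of induced modules over solvable algebras \cite[Ch.~5]{SF}. Lemma \ref{KW} is due to Kreknin and Winter \cite{Kr,Wi}, and the order of induction in Lemma \ref{rankone} is modeled on Kreknin's. Lemma \ref{gen} and the reduction to rank $2$ in Corollary \ref{minimal} go back to Schue \cite{Sc}. The passage from $A$ to $A_1$ in Lemma \ref{deep} is taken from Guillemin \cite{Gu}. All these statements are proved below.

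\subsection{Main results}
The answer to question \eqref{Q} is negative.

\begin{Main}
Let $\fg$ be a simple Lie algebra over $\Kee$ with $\rho(\fg)\leq r$; this holds, in particular, if $\TR(\fg)\leq r$. Then
\[
\log_p\dim\fg\leq C\,r^3p^r .
\]
\end{Main}

The paper has four parts.

(1) Every Cartan subalgebra of toral rank $r$ lies in a proper subalgebra that has codimension at most $Cr(1+\log r)^2$ in each root space (Theorem \ref{A}).

(2) The dimension of $\fg$ is bounded explicitly in terms of $\rho(\fg)$ and the codimension of any proper subalgebra (Theorem \ref{B}). Together with (1), this gives the Main Theorem.

(3) The Main Theorem holds for simple Lie superalgebras if $p>2$ (Theorem \ref{super}).

(4) There are finitely many families of simple Lie algebras in each rank. The dimension of $\fg$ is bounded in terms of a single centralizer in $\og$, and minimal simple Lie algebras have bounded dimension (\S\ref{secCor}).

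\subsection{Open problems}
\textbf{1.} Our bound is doubly exponential in $r$. For $p>3$, the restricted simple Hamiltonian algebra of absolute toral rank $r$ has dimension $p^{2r}-2$. Is $\dim\fg\leq p^{Cr}$ for $p=2$ and $3$?

\textbf{2.} Corollary \ref{families} provides a finite list in each rank but does not name its members, and the bound is far too large for an enumeration. The conjecture of \cite{KD} itself remains open.

\textbf{3.} Premet and Strade \cite{PS06} conjectured that $\Aut(\fg)$ is infinite for every simple $\fg$. Corollary \ref{sand} proves this only when $\dim\fg$ is large compared with the number of roots of some Cartan subalgebra.

\section{Solvable algebras and $\Zee/p$-gradings}\label{secSolv}

Lie's theorem fails in characteristic $p$. The following weak substitute suffices for us.

\begin{Lemma}\label{solv}
Let $\fs$ be a solvable Lie algebra, and let $V$ be an $\fs$-module with $1\leq\dim V\leq2^t$, where $t$ is real. Then there is a nonzero $v\in V$ whose annihilator has codimension at most $(2t+2)^2$ in $\fs$.
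\end{Lemma}

\begin{proof}
We begin with a general estimate. Let $\fa$ be an abelian ideal of a Lie algebra $\fb\subset\mathfrak{gl}(V)$. Choose $\lambda\in\fa^*$ such that
\[
V^\lambda:=\{v\in V\mid av=\lambda(a)v\text{ for all }a\in\fa\}\neq0.
\]
The subalgebra of elements that preserve $V^\lambda$ is $\fb^\lambda:=\{x\in\fb\mid\lambda([\fa,x])=0\}$. We claim that
\begin{equation}\label{ind}
\dim V\geq2^c\dim V^\lambda,\quad\text{where }c=\dim\fb/\fb^\lambda .
\end{equation}
Choose $a_1,\dots,a_c\in\fa$ and $x_1,\dots,x_c\in\fb$ with $\lambda([a_i,x_j])=\delta_{ij}$. Let $V_d$ be the span of the vectors $y_1\cdots y_jv$, where $j\leq d$, $y_i\in\fb$ and $v\in V^\lambda$. By induction on $d$, for $a\in\fa$ we have
\[
(a-\lambda(a))\,y_1\cdots y_dv\equiv\sum_j\lambda([a,y_j])\,y_1\cdots\widehat{y_j}\cdots y_dv\pmod{V_{d-2}}.
\]
For $I\subset\{1,\dots,c\}$, let $x_I=\prod_{i\in I}x_i$ and $b_I=\prod_{i\in I}(a_i-\lambda(a_i))$, with the factors in increasing order. The congruence gives $b_Jx_Iv=\delta_{IJ}v$ whenever $|J|\geq|I|$ and $v\in V^\lambda$. Hence the map $(v_I)\mapsto\sum x_Iv_I$ from $(V^\lambda)^{2^c}$ to $V$ is injective. This proves \eqref{ind}.

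We prove the lemma by induction on $\dim V$. We may assume that $V$ is irreducible, that $\fs\subset\mathfrak{gl}(V)$, and that $\fs$ contains the scalars $\Kee$.

Suppose that $\fs$ has an abelian ideal $\fa\not\subset\Kee$, and apply \eqref{ind} with $\fb=\fs$. Here $c\geq1$, because otherwise $V^\lambda=V$. By induction, some nonzero $v\in V^\lambda$ satisfies
\[
\dim\fs v\leq c+\dim\fs^\lambda v\leq c+(2(t-c)+2)^2\leq(2t+2)^2.
\]

Now suppose that every abelian ideal lies in $\Kee$. Let $\fb$ be maximal among the ideals of $\fs$ with $[\fb,\fb]\subset\Kee\subset\fb$, and let $d=\dim\fb/\Kee$. The center of $\fb$ is an abelian ideal of $\fs$, so it equals $\Kee$. Thus the bracket is a nondegenerate form on $\fb/\Kee$. Apply \eqref{ind} to the preimage $\fa\subset\fb$ of an isotropic subspace of dimension $\lfloor d/2\rfloor$. We obtain $\lfloor d/2\rfloor\leq t$, so $d\leq2t+1$.

The centralizer $\fc$ of $\fb$ in $\fs$ is an ideal. If $\fc\neq\Kee$, the last nonzero derived algebra of $\fc/\Kee$ gives an ideal $\fd$ of $\fs$ with $[\fd,\fd]\subset\Kee\subsetneq\fd\subset\fc$. Then $\fb+\fd$ contradicts the maximality of $\fb$. Hence $\fc=\Kee$, and $\fs/\Kee$ embeds in $\operatorname{Hom}(\fb/\Kee,\fb)$. So $\dim\fs\leq1+d(d+1)\leq(2t+2)^2$, and any nonzero $v$ will do.
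\end{proof}

\begin{Lemma}[Kreknin, Winter]\label{KW}
Let $\fr=\bigoplus_{i\in\Zee/p}\fr_i$ be a graded Lie algebra. If all elements of $\fr_0$ act nilpotently on $\fr$, then $\fr$ is solvable.
\end{Lemma}

\begin{proof}
The derived series consists of graded subalgebras, so it suffices to show that $\fr=[\fr,\fr]$ implies $\fr=0$. Write $\fr_p=\fr_0$, and let $G_j$ be the subalgebra generated by $\fr_j,\dots,\fr_p$. Then $G_1=\fr$. Suppose that $G_j=\fr$, where $j<p$. Since $\fr=[\fr,\fr]$, we have
\[
\fr_j=\sum_{j\leq a\leq p}[\fr_{p+j-a},\fr_a].
\]
The summands with $j<a<p$ lie in $G_{j+1}$, and the other two equal $[\fr_0,\fr_j]$. So the $\fr_0$-module $W=\fr_j/(\fr_j\cap G_{j+1})$ satisfies $\fr_0W=W$. By Engel's theorem $W=0$, and hence $G_{j+1}=\fr$. Thus $\fr=G_p=\fr_0$ is nilpotent, and $\fr=0$.
\end{proof}

The next lemma replaces the classification of algebras of toral rank $1$.

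\begin{Lemma}\label{rankone}
Let $\fs=\bigoplus_{i\in\Zee/p}\fs_i$ be a graded Lie algebra. Let $\beta\colon\fs_0\to\Kee$ be a function such that each $h\in\fs_0$ has no eigenvalue on $\fs_i$ other than $i\beta(h)$. Suppose that $\beta$ vanishes on a subalgebra $\fp\subset\fs_0$ with $\dim\fs_0/\fp\leq k$. Then $\fs$ has a solvable graded subalgebra $\fr$ such that $\beta$ vanishes on $\fr_0$ and
\[
\dim\fs_i/\fr_i\leq2^{p-2}k\quad\text{for all }i .
\]
\end{Lemma}

\begin{proof}
Set $c_0=k$ and $c_j=2^{j-1}k$ for $j\geq1$. For each $j=0,\dots,p-1$, we construct a graded subalgebra $\fr$ such that $\beta$ vanishes on $\fr_0$ and $\dim\fs_a/\fr_a\leq c_j$ for $0\leq a\leq j$. For $j=0$, take $\fr=\fp$.

Let $j\geq1$, and let $\fr$ be the subalgebra constructed for $j-1$. If $\fr_j=\fs_j$, we keep $\fr$. Otherwise, $\fr_0$ acts by nilpotent operators on the nonzero space $\fs_j/\fr_j$. By Engel's theorem, there is a nonzero $\ell\in\fs_j^*$ such that
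\[
\ell(\fr_j)=0,\qquad\ell([\fr_0,\fs_j])=0 .
\]
Extend $\ell$ by zero to the other components. We check that the graded subalgebra $\fst(\ell)$ has the properties required for $j$.

If $h\in\fst(\ell)_0$, then $\ad h$ is not surjective on $\fs_j$. So $j\beta(h)=0$, and $\beta(h)=0$.

The codimension of $\fst(\ell)_a$ in $\fs_a$ is the rank of $\ell([\,\cdot\,,\,\cdot\,])$ on $\fs_a\times\fs_{j-a}$. This form vanishes on $\fr_0\times\fs_j$ if $a=0$, on $\fs_j\times\fr_0$ if $a=j$, and on $\fr_a\times\fr_{j-a}$ if $0<a<j$. By \eqref{iso}, its rank is at most $c_{j-1}$ in the first two cases, and at most $2c_{j-1}$ in the third. The third case occurs only for $j\geq2$, so the rank is always at most $c_j$.

The subalgebra obtained for $j=p-1$ is solvable by Lemma \ref{KW}.
\end{proof}

\section{Every Cartan subalgebra lies in a subalgebra of small codimension}\label{secCartan}

In this section, $\fg$ is a simple Lie algebra and $\fh$ is any of its Cartan subalgebras.

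\begin{Theorem}\label{A}
Let $r$ be the toral rank of $\fh$. There is a proper subalgebra $\fm\supset\fh$ of $\fg$ such that
\[
\dim\fg_\beta/(\fg_\beta\cap\fm)\leq C\,r(1+\log r)^2\quad\text{for all }\beta\in\Delta .
\]
In particular, $\codim\fm\leq C\,|\Delta|\,r(1+\log r)^2$.
\end{Theorem}

\begin{Lemma}\label{gen}
If $\Gamma_1$ is a proper subgroup of $\Gamma$, then the spaces $\fg_\gamma$ with $\gamma\notin\Gamma_1$ generate $\fg$. Hence, for any proper subalgebra $\fm\supset\fh$, the weights of $\fg/\fm$ span $\Gamma$.
\end{Lemma}

\begin{proof}
These spaces generate a nonzero subalgebra. It is normalized by its generators and by every $\fg_\delta$ with $\delta\in\Gamma_1$, so it is an ideal. For the second claim, let $\Gamma_1$ be the span of the weights of $\fg/\fm$. Then $\fg_\gamma\subset\fm$ for all $\gamma\notin\Gamma_1$, so $\Gamma_1$ cannot be proper.
\end{proof}

Since a root need not be linear, we replace it by a linear form.

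\begin{Lemma}\label{forms}
For each $\alpha\in\Delta$, there is a form $\chi_\alpha\in\fg^*$ whose stabilizer $\fm^\alpha$ is a proper subalgebra containing $\fh$ and has the following property.

Let $\beta\in\Delta$, and let $B_+\subset\fg_\beta$ and $B_-\subset\fg_{-\beta}$ be subspaces of codimension at most $c$. If $\alpha$ vanishes on the subspace $[B_+,B_-]$ of $\fh$, then
\[
\dim\fg_\beta/(\fg_\beta\cap\fm^\alpha)\leq4c .
\]
\end{Lemma}

\begin{proof}
Fix an irreducible $\fh$-submodule $W\subset\fg_\alpha$. Let $\fz$ be the ideal of $\fh$ formed by the elements that act on $W$ as scalars. The scalar by which $z\in\fz$ acts is $\alpha(z)$, so $\alpha$ is linear on $\fz$ and vanishes on $[\fz,\fh]$.

If $\fz=\fh$, set $\chi_\alpha=\alpha$. If $\fz\neq\fh$, the nilpotent algebra $\fh/\fz$ has a nonzero center. Fix $h_0\in\fh\setminus\fz$ with $[h_0,\fh]\subset\fz$, and set
\[
\chi_\alpha(h)=\alpha([h_0,h])\quad\text{for }h\in\fh .
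\]
This linear form is nonzero, for otherwise $h_0$ would commute with $\fh$ on $W$ and lie in $\fz$ by Schur's lemma. In both cases $\chi_\alpha([\fh,\fh])=0$; in the second case, this is because $[h_0,[\fh,\fh]]\subset[\fz,\fh]$.

Extend $\chi_\alpha$ by zero to the root spaces. Then $\fm^\alpha\supset\fh$, and $\fm^\alpha\neq\fg$ since $\fg=[\fg,\fg]$. The dimension to be estimated is the rank of $\chi_\alpha([\,\cdot\,,\,\cdot\,])$ on $\fg_\beta\times\fg_{-\beta}$.

As $\alpha$ vanishes on $\fz\cap[B_+,B_-]$, there is a $\lambda\in\fh^*$ that equals $\alpha$ on $\fz$ and vanishes on $[B_+,B_-]$. By \eqref{iso}, the form $\omega(x,y)=\lambda([x,y])$ has rank at most $2c$ on $\fg_\beta\times\fg_{-\beta}$. If $\fz=\fh$, then $\chi_\alpha=\lambda$ on $\fh$, and we are done. Otherwise
\[
\chi_\alpha([x,y])=\lambda([h_0,[x,y]])=\omega([h_0,x],y)+\omega(x,[h_0,y]),
\]
and this form has rank at most $4c$.
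\end{proof}

The auxiliary form $\lambda$ depends on $\beta$ and $B_\pm$, but $\chi_\alpha$ does not. This allows us to combine estimates obtained for different roots.

\begin{proof}[Proof of Theorem \ref{A}]
Fix the subalgebras $\fm^\alpha$ of Lemma \ref{forms}, and set
\[
n:=\max_{\alpha,\beta\in\Delta}\dim\fg_\beta/(\fg_\beta\cap\fm^\alpha),\qquad u:=\bigl(2\log_2(pn)+2\bigr)^2 .
\]
We have $n\geq1$, and it suffices to show that $n\leq Cr(1+\log r)^2$.

Fix $\beta\in\Delta$. Consider the $\Zee/p$-graded subalgebra and the $\fm^\beta$-module
\[
\fs:=\bigoplus_{i\in\Zee/p}\fg_{i\beta},\qquad V:=\fg/\fm^\beta .
\]
All weight spaces of $V$ have dimension at most $n$. By Lemma \ref{gen}, we can choose weights $\gamma_1,\dots,\gamma_r$ of $V$ that form a basis of $\Gamma$.

\smallskip
\textit{Step 1: a large solvable subalgebra of $\fs$.} Apply Lemma \ref{solv} to the $\fh$-module $V_{\gamma_j}$. We obtain a nonzero vector whose annihilator has codimension at most $u$ in $\fh$. The function $\gamma_j$ vanishes on this annihilator. The intersection $\fp$ of these $r$ annihilators is a subalgebra of codimension at most $ru$ in $\fh$, and all roots vanish on $\fp$. By Lemma \ref{rankone}, there is a solvable graded subalgebra $\fr\subset\fs$ such that $\beta$ vanishes on $\fr_0$ and
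\[
\dim\fs_i/\fr_i\leq c:=2^{p-2}ru\quad\text{for all }i.
\]

\smallskip
\textit{Step 2: most of $\fr$ acts on $V$.} For $i\neq0$, the root $\beta$ vanishes on $[\fr_i,\fr_{-i}]\subset\fr_0$. By Lemma \ref{forms}, the space $\fs_i\cap\fm^\beta$ has codimension at most $4c$ in $\fs_i$. Also, $\fs_0=\fh\subset\fm^\beta$. So the solvable graded algebra $\fq:=\fr\cap\fm^\beta$ satisfies $\dim\fs_i/\fq_i\leq5c$ for all $i$.

\smallskip
\textit{Step 3: passing from $\beta$ to all roots.} The algebra $\fq$ preserves each of the spaces
\[
V^j:=\bigoplus_{i\in\Zee/p}V_{\gamma_j+i\beta},\qquad 1\leq j\leq r,
\]
and $1\leq\dim V^j\leq pn$. By Lemma \ref{solv}, there are nonzero vectors $v_j\in V^j$ whose annihilators have codimension at most $u$ in $\fq$. Set
\[
B_i:=\{x\in\fq_i\mid xv_1=\dots=xv_r=0\}.
\]
Then $\dim\fs_i/B_i\leq5c+ru$ and $[B_1,B_{-1}]\subset B_0$.

Let $h\in B_0$. Since $\beta(h)=0$, the only eigenvalue of $h$ on $V^j$ is $\gamma_j(h)$. Since $hv_j=0$, we get $\gamma_j(h)=0$ for all $j$. Thus \textbf{every} root $\alpha$ vanishes on $[B_1,B_{-1}]$. By Lemma \ref{forms},
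\[
\dim\fg_\beta/(\fg_\beta\cap\fm^\alpha)\leq4(5c+ru)\leq6\cdot2^pru\quad\text{for all }\alpha\in\Delta .
\]

\smallskip
\textit{Step 4: conclusion.} As $\beta$ was arbitrary, we have proved that
\begin{equation}\label{BWineq}
n\leq24\cdot2^p\,r\,\bigl(1+\log_2(pn)\bigr)^2 .
\end{equation}
Since $(1+\log_2(pn))^2\leq C\sqrt n$, this implies $n\leq Cr^2$. Substituting this estimate in the right-hand side of \eqref{BWineq}, we obtain $n\leq Cr(1+\log r)^2$.
\end{proof}

\section{The toral rank bounds the shearing vector}\label{secShear}

\begin{Theorem}\label{B}
Let $\fg$ be a simple Lie algebra with $\rho(\fg)\leq r$, and let $\fm$ be a proper subalgebra of codimension $m$. Set $b:=\lceil\log_p2m\rceil$. Then
\[
\dim\fg\leq m\,p^{\,m(3r+2b)} .
\]
\end{Theorem}

The right-hand side increases with $m$, so we assume in this section that $\fm$ is a maximal subalgebra. Derivations of $\fg$ act on $\fg^*$ in the usual way, and $\perp$ denotes the annihilator of a subspace.

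\begin{Lemma}\label{deep}
Let $0\neq\eta\in\fm^\perp$, and let $w$ be a nilpotent derivation of $\fg$ with $w\eta=0$. Then $w^{p^{2b}}(\fg)\subset\fm$.
\end{Lemma}

\begin{proof}
Let $E_j\subset\fg^*$ be the span of the forms $x_1\cdots x_i\eta$, where $i\leq j$ and $x_1,\dots,x_i\in\fg$. We first show that
\begin{equation}\label{Em}
\fm^\perp\subset E_m .
\end{equation}
Let $E$ be the $\fm$-submodule generated by $\eta$. It lies in $\fm^\perp$, so $\dim E\leq m$ and $E\subset E_{m-1}$. The space $A:=E^\perp$ is $\fm$-invariant, and $\fm\subset A\neq\fg$. Set
\[
A_1:=(E+\fg E)^\perp=\{y\in A\mid[y,\fg]\subset A\}.
\]
By the Jacobi identity, $A_1$ is a subalgebra normalized by $\fm$. So $\fm+A_1$ is a subalgebra contained in $A$. By maximality, $A_1\subset\fm$. Hence $\fm^\perp\subset E+\fg E$, which gives \eqref{Em}.

The form $\eta([\,\cdot\,,\,\cdot\,])$ vanishes on $\fm\times\fm$, so $\codim\fst(\eta)\leq2m\leq p^b$ by \eqref{iso}. The nilpotent operator $w$ preserves $\fst(\eta)$. Therefore the derivation $w_1:=w^{p^b}$ maps $\fg$ into $\fst(\eta)$. We have
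\[
w_1(x_1\cdots x_j\eta)=\sum_ix_1\cdots w_1(x_i)\cdots x_j\eta .
\]
The factor $w_1(x_i)$ kills $\eta$, and it can be moved to the right modulo shorter products. Thus $w_1E_j\subset E_{j-1}$, where $E_{-1}=0$. Since $p^b\geq m+1$, the operator $w_1^{p^b}$ kills $E_m$. By \eqref{Em}, it kills $\fm^\perp$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
\textit{Step 1: the height of $\fm$.} The normalizer $\fn:=\{z\in\og\mid[z,\fm]\subset\fm\}$ is a restricted subalgebra containing $\fm$. For $j\geq-1$, set
\[
P_j:=\Span(x^{p^i}\mid x\in\fg,\ 0\leq i\leq j),\qquad F_j:=\fn+P_j .
\]
By Jacobson's formula, $(y+z)^p-y^p-z^p\in[\og,\og]\subset\fg$ for all $y,z\in\og$. Hence the $p$th power maps $P_j$ into $P_{j+1}$, and by induction
\begin{equation}\label{jac}
(y+z)^{p^j}\equiv y^{p^j}+z^{p^j}\pmod{P_{j-1}}\quad\text{for }y,z\in\og,\ j\geq0 .
\end{equation}
So $x\mapsto x^{p^j}$ induces a semilinear surjection $\fg/\fm\to F_j/F_{j-1}$, and $\dim F_j/F_{j-1}\leq m$.

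Let $k$ be the least integer $\geq-1$ with $F_k=\og$. (For $\mathfrak{vect}(m;\underline N)$ and its standard subalgebra, $k+1$ is the largest coordinate of the shearing vector $\underline N$.) Then $\dim\og/\fn\leq m(k+1)$. The restricted $\og$-module $\fg^*$ is irreducible, so it is generated by the $\fn$-submodule $\fm^\perp$. By the PBW theorem,
\begin{equation}\label{pbw}
\dim\fg\leq m\,p^{\dim\og/\fn}\leq m\,p^{m(k+1)} .
\end{equation}
It remains to prove that $k+1\leq3r+2b$. We may assume that $k\geq0$.

\smallskip
\textit{Step 2: a root of a linear form.} Choose a nonzero linear form $\xi$ on $\og$ that vanishes on $F_{k-1}$, and set
\[
\eta(z):=\xi(z^{p^k})^{1/p^k}\quad\text{for }z\in\og .
\]
By \eqref{jac}, the function $\eta$ is linear. It vanishes on $\fn$. It does not vanish on $\fg$, because $\og$ is spanned by $F_{k-1}$ and the elements $x^{p^k}$ with $x\in\fg$.

Let $e\geq0$ be the least integer such that $x_\rn^{p^e}\in\fn$ for \textbf{all} $x\in\fg$, and let $f:=\max(e-k,0)$. If $j\geq f$, then $x_\rn^{p^{j+k}}\in\fn$, and so $\eta(x_\rn^{p^j})=0$. Therefore
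\begin{equation}\label{shift}
\eta(x^{p^j})=\eta(x_\rs^{p^j})\quad\text{for all }x\in\fg\text{ and }j\geq f .
\end{equation}

\smallskip
\textit{Step 3: counting parameters.} Consider the polynomial map
\[
\varphi\colon\fg\to\Kee^{2r+1},\qquad\varphi(x)=\bigl(\eta(x^{p^j})\bigr)_{f\leq j\leq f+2r}.
\]
Extend $\eta$ linearly to $\End(\fg)$. By \eqref{shift} and \eqref{ss}, the coordinates of $\varphi(x)$ are $\sum_i\lambda_i^{p^j}\eta(t_i)$, with at most $r$ summands. So the image of $\varphi$ lies in the image of the polynomial map
\[
\Kee^{2r}\to\Kee^{2r+1},\qquad(\lambda,\mu)\mapsto\Bigl(\sum_{1\leq i\leq r}\lambda_i^{p^j}\mu_i\Bigr)_{f\leq j\leq f+2r}.
\]
Thus $\varphi$ is not dominant, and its differential is not surjective at any point.

If $q$ is a power of $p$, the differential of $x\mapsto x^q$ at $x$ sends $y$ to
\[
\sum_{0\leq i<q}x^iyx^{q-1-i}=(\ad x)^{q-1}y .
\]
Hence, for each $x\in\fg$, there are scalars $c_f,\dots,c_{f+2r}$, not all zero, such that
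\[
\sum_jc_j\,\eta\bigl((\ad x)^{p^j-1}y\bigr)=0\quad\text{for all }y\in\fg .
\]
Replacing $y$ by $[x,y]$, we see that $\sum_jc_jx^{p^j}$ lies in the restricted subalgebra
\[
\fd:=\{z\in\og\mid\eta([z,\fg])=0\}.
\]
So does its nilpotent part $\sum_jc_jx_\rn^{p^j}$. Let $j_0$ be the least index with $c_{j_0}\neq0$. Taking iterated $p$th powers of this nilpotent part and using downward induction on $j$, we get $x_\rn^{p^j}\in\fd$ for all $j\geq j_0$. In particular, $w=x_\rn^{p^{f+2r}}$ lies in $\fd$.

By Lemma \ref{deep}, applied to $\eta|_\fg$, we have $w^{p^{2b}}\in\fn$. This holds for every $x\in\fg$, so
\begin{equation}\label{ef}
e\leq f+2r+2b .
\end{equation}

\smallskip
\textit{Step 4: conclusion.} If $e\geq k$, then $f=e-k$, and \eqref{ef} reads $k\leq2r+2b$. As $r\geq1$, we get $k+1\leq3r+2b$.

If $e<k$, then $f=0$ and $e\leq2r+2b$. Given $x\in\fg$, choose an additive subgroup $\Lambda\subset\Kee$ of order $p^r$ that contains the eigenvalues of $x$. The polynomial $\Phi(T)=\prod_{\lambda\in\Lambda}(T-\lambda)$ is a monic linear combination of $T,T^p,\dots,T^{p^r}$, and $\Phi(x_\rs)=0$. For $j\geq e+r$, it follows that
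\[
\Phi(x)^{p^{j-r}}=\Phi(x_\rn)^{p^{j-r}}\in\fn,
\]
and so $x^{p^j}\in F_{j-1}$. Thus $F_j=F_{j-1}$ for all $j\geq e+r$, and $k+1\leq e+r\leq3r+2b$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \eqref{rk}, a Cartan subalgebra of $\fg$ has toral rank at most $r$, and hence fewer than $p^r$ roots. Theorem \ref{A} gives a proper subalgebra of codimension $m\leq Cp^rr(1+\log r)^2$. Then $b\leq Cr$, and Theorem \ref{B} gives
\[
\log_p\dim\fg\leq Cp^rr^2(1+\log r)^2\leq Cr^3p^r .\qedhere
\]
\end{proof}

\section{Superization}

Let $p>2$, and let $\fg=\fg_\ev\oplus\fg_\od$ be a simple Lie superalgebra. Let $\og_\ev$ be the restricted closure of $\ad\fg_\ev$ in $\End(\fg)$, and set $\rho(\fg):=\max_{x\in\fg_\ev}\rho(x)$. This number is at most the largest dimension of a torus in $\og_\ev$.

\begin{Theorem}\label{super}
If $\rho(\fg)\leq r$, then $\log_p\dim\fg\leq Cr^3p^r$.
\end{Theorem}

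\begin{proof}
We repeat \S\S\ref{secSolv}--\ref{secShear} with all subspaces, chosen vectors and linear forms homogeneous, and with the usual signs. Engel's theorem applies to a Lie superalgebra of operators as soon as its even elements are nilpotent, because $x^2=\frac12[x,x]$ for odd $x$. The remaining changes are these.

\textit{Roots.} Take a Cartan subalgebra $\fh_\ev$ of $\fg_\ev$, and let $\fh$ be its generalized zero weight space in $\fg$. By Engel's theorem $\fh$ is nilpotent, so $\Delta\neq\emptyset$. Weights are functions on $\fh_\ev$; we extend them by zero to $\fh_\od$. The hypotheses on eigenvalues in Lemmas \ref{KW} and \ref{rankone} now concern even elements. The proofs of these two lemmas, of Lemma \ref{gen} and of \eqref{rk} are unchanged.

\textit{Lemma \ref{solv}.} The odd elements of an abelian ideal $\fa$ anticommute and have square zero. Hence $V^\lambda\neq0$ for some even $\lambda$. The proof of \eqref{ind} uses only products of distinct $x_i$, and now gives $b_Jx_Iv=\pm\delta_{IJ}v$. The form on $\fb/\Kee$ is symplectic on the even part and symmetric on the odd part. So it still has a homogeneous isotropic subspace of dimension $\lfloor d/2\rfloor$.

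\textit{Lemma \ref{forms}.} The odd part of $\fz$ consists of the elements that act on $W$ as zero. The element $h_0$ may be odd, and we must check that $\chi_\alpha\neq0$ in this case. If $\chi_\alpha=0$, then $h_0$ supercommutes with $\fh$ on $W$; in particular, $h_0^2W=0$. The kernel of $h_0$ is then a nonzero submodule of $W$. So $h_0W=0$, contrary to $h_0\notin\fz$. Theorem \ref{A} now follows as before.

\textit{Theorem \ref{B}.} Lemma \ref{deep} holds for even $w$ with the same proof. Define $\fn$, $P_j$, $F_j$ and $\eta$ in $\og_\ev$, and let $x$ and $y$ run over $\fg_\ev$. Extend $\eta|_{\fg_\ev}$ by zero to $\fg_\od$. Then $\eta([z,\fg_\od])=0$ for all $z\in\og_\ev$, so Steps 2--4 apply and give $k+1\leq3r+2b$. The subspace $\fm^\perp$ is invariant under the subalgebra $\fn\oplus\fm_\od$ of $\og_\ev\oplus\fg_\od$. The PBW theorem therefore gives $\dim\fg\leq m\,2^mp^{m(k+1)}$ in place of \eqref{pbw}. The factor $2^m$ only changes the constant $C$.
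\end{proof}

\section{What the bound means for the classification}\label{secCor}

We return to Lie algebras and to an arbitrary $p$.

\begin{Corollary}\label{families}
Fix $r$.

\textup{1.} Over a given finite field, there are finitely many absolutely simple Lie algebras whose absolute toral rank over the algebraic closure is at most $r$.

\textup{2.} There is a finite list of simple Lie algebras, all defined over finite fields, with the following property. Every simple Lie algebra over $\Kee$ of absolute toral rank at most $r$ lies in an irreducible algebraic family of simple Lie algebras that contains a member of the list.
\end{Corollary}

\begin{proof}
Only finitely many dimensions $d$ occur, which proves the first claim. Having an ideal of a given dimension is a closed condition on a bracket, since Grassmannians are complete. So the simple Lie brackets on $\Kee^d$ form a quasi-affine variety defined over $\Fee_p$. It has finitely many irreducible components. Choose a point over $\overline{\Fee}_p$ on each of them.
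\end{proof}

The next statement is an analog of the Brauer--Fowler theorem on finite simple groups \cite{BF}.

\begin{Corollary}
Let $\fg$ be simple, and let $\fd$ be either $\og$ or $\mathfrak{der}(\fg)$. If some element of $\fd$ has a centralizer of dimension $d$ in $\fd$, then $\log_p\dim\fg\leq Cd^3p^d$.
\end{Corollary}

\begin{proof}
By semicontinuity, a generic $z\in\fd$ satisfies $\rho(z)\geq\rho(\fg)$ and has a centralizer of dimension at most $d$. This centralizer contains all $z^{p^j}$, so $\rho(z)\leq d$.
\end{proof}

\begin{Corollary}\label{minimal}
The simple Lie algebras all of whose proper subalgebras are solvable have dimension bounded in terms of $p$. Hence every nonsolvable Lie algebra has a simple subquotient of dimension at most $C$.
\end{Corollary}

\begin{proof}
Let $\fg$ be such an algebra, and let $\fh$ be the Fitting null component of a generic $x\in\fg$. Evaluation at $x$ maps $\Gamma$ onto a group of rank $\rho(\fg)$. So it suffices to show that $\Gamma$ is spanned by two roots. For $\gamma\in\Delta$, let $\fii_\gamma:=[\fg_\gamma,\fg_{-\gamma}]$; this is an ideal of $\fh$.

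Let $\beta\in\Delta$, and let $\fii\subset\fh$ be a subspace on which not all roots vanish. We claim that some root $\gamma$ satisfies $\gamma|_{\fii}\neq0$ and $\beta|_{\fii_\gamma}\neq0$. By Lemma \ref{gen}, $\fh$ is the sum of the $\fii_\gamma$ with $\gamma|_{\fii}\neq0$. Suppose that $\beta$ vanishes on all these ideals. By Engel's theorem, each of them kills every irreducible $\fh$-submodule of $\fg_\beta$. Then $\beta=0$, a contradiction.

For $\fii=\fh$, the claim gives a root, which we now call $\beta$, such that not all roots vanish on $\fii_\beta$. For $\fii=\fii_\beta$, it gives a root $\gamma$ with $\gamma|_{\fii_\beta}\neq0$ and $\beta|_{\fii_\gamma}\neq0$. The subalgebra generated by $\fg_{\pm\beta}$ and $\fg_{\pm\gamma}$ then equals its derived algebra. It is not solvable, so it is $\fg$. Thus $\beta$ and $\gamma$ span $\Gamma$.

For the last statement, take a nonsolvable subquotient of least dimension.
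\end{proof}

Recall that $x\in\fg$ is a \textit{sandwich} if $[x,[x,\fg]]=0$ and $[[x,\fg],[x,\fg]]=0$.

\begin{Corollary}\label{sand}
There is a constant $C$ with the following property. Let a simple Lie algebra $\fg$ have a Cartan subalgebra of toral rank $r$ with $s$ roots. If
\[
\dim\fg>C\bigl(s\,r(1+\log r)^2\bigr)^4,
\]
then $\fg$ contains a nonzero sandwich, and $\Aut(\fg)$ is infinite.
\end{Corollary}

\begin{proof}
Let $\fm$ be as in Theorem \ref{A}, and let $m=\codim\fm$. For a suitable $C$, we have $\dim\fg>4m^4$. Consider the filtration
\[
\mathcal L_{-1}=\fg,\qquad\mathcal L_0=\fm,\qquad\mathcal L_{j+1}=\{x\in\mathcal L_j\mid[x,\fg]\subset\mathcal L_j\}\quad\text{for }j\geq0.
\]
It satisfies $[\mathcal L_i,\mathcal L_j]\subset\mathcal L_{i+j}$, and it reaches $0$ since $\fg$ is simple. For $j\geq0$, the space $\mathcal L_j/\mathcal L_{j+1}$ embeds in $\operatorname{Hom}(\fg/\fm,\mathcal L_{j-1}/\mathcal L_j)$. Hence $\codim\mathcal L_3\leq m+m^2+m^3+m^4<\dim\fg$.

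So the last nonzero term $\mathcal L_h$ has $h\geq3$, and $\mathcal L_{2h-2}=0$. Every nonzero $x\in\mathcal L_h$ is therefore a sandwich. The maps $1+t\ad x$, where $t\in\Kee$, are distinct automorphisms of $\fg$.
\end{proof}

\end{document}
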